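\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ab}{\bm\alpha,\bm\beta}
\DeclareMathOperator{\cpc}{Cap}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Contingency tables up to a simply exponential factor]{The number of contingency tables up to a simply exponential factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the number of $m\times n$ \emph{contingency tables} up to a factor of $12^{m+n-1}$, for all marginals and all cell bounds. The estimate is the \emph{capacity} divided by the square root of a covariance determinant. We also sharpen the lower bound of Br\"and\'en, Leake and Pak, and extend the estimate to all \emph{totally unimodular polytopes}. As an application, Barvinok's log-concavity inequality holds up to a factor which depends only on the number of constraints.
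\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{contingency table} with marginals $\bm\alpha\in\N^m$ and $\bm\beta\in\N^n$ is a nonnegative integer matrix with row sums $\bm\alpha$ and column sums $\bm\beta$. The number $\CT(\ab)$ of such tables is of interest in statistics and combinatorics, and is hard to compute exactly.

The standard estimate is the capacity of the generating function, which is always an upper bound. Barvinok~\cite{Bar09} showed that it exceeds $\CT(\ab)$ by a factor of at most $N^{O(m+n)}$, where $N$ is the sum of the entries. Br\"and\'en, Leake and Pak~\cite{BLP} reduced this factor to about $\prod_i e(\alpha_i+1)\prod_j e(\beta_j+1)$. Recently, Leake and Mohammadi Yekta~\cite{LMa,LMb} proved bounds of the same type for integer flows and totally unimodular polytopes. All these ratios grow with the marginals. For capacity alone this is unavoidable, so the problem is to find the right correction term.

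We find this term up to a factor $e^{O(m+n)}$. Here is the result for unrestricted tables. Let
\[
g(z):=(z+1)\log(z+1)-z\log z .
\]
The \emph{typical matrix} $(z_{ij})$ maximizes $\sum g(z_{ij})$ over nonnegative real matrices with marginals $(\ab)$, and the capacity is $\cpc_{\bm\alpha\bm\beta}=\exp\sum g(z_{ij})$. Put $v_{ij}:=z_{ij}(z_{ij}+1)$. Let $\Sigma$ be the symmetric matrix indexed by the rows $2,\dots,m$ and the columns $1,\dots,n$ of the table, with diagonal entries $\sum_jv_{ij}$ and $\sum_iv_{ij}$, with entry $v_{ij}$ for the pair (row $i$, column $j$), and with zeros elsewhere.

\begin{theorem}[special case of Theorem~\ref{t:main}]\label{t:intro}
For all $\ab$ with $\sum_i\alpha_i=\sum_j\beta_j$, we have
\[
2^{m+n-1}\,\frac{\cpc_{\bm\alpha\bm\beta}}{\sqrt{\det(I+\Sigma)}}\ \ge\ \CT(\ab)\ \ge\ \frac1{6^{m+n-1}}\,\frac{\cpc_{\bm\alpha\bm\beta}}{\sqrt{\det(I+\Sigma)}}\,.
\]
\end{theorem}

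To our knowledge, this is the first formula for $\CT(\ab)$ which holds for all marginals with an error depending only on $m$ and $n$. The middle expression is essentially the Gaussian approximation of Barvinok and Hartigan~\cite{BH10,BH12}, who proved it accurate under smoothness assumptions on the marginals. The theorem says that without any assumptions it is off by at most a constant per constraint. An exponential error does occur (\S\ref{ss:sharp}). When $m=n$ and all marginals equal $n$, both the lower bound of~\cite{BLP} and the upper bound of Shapiro~\cite{Sha} are off by $n^{n}e^{O(n)}$ (\S\ref{ss:uniform}).

\medskip\noindent
{\bf Paper structure.} Section~\ref{sec:main} states the counting results and compares them with earlier work. They follow from the probability estimates in Section~\ref{sec:random}. Sections~\ref{sec:lines} and~\ref{sec:penalty} develop the tools, and Sections~\ref{sec:lower} and~\ref{sec:upper} prove the lower and upper estimates. We deduce the counting results in Section~\ref{sec:proofs}, give examples in Section~\ref{sec:examples}, and say what remains open in Section~\ref{sec:final}.

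\section{Main results and prior work}\label{sec:main}

\subsection{Definitions}\label{ss:def}
Let $K=(k_{ij})$ have entries in $\N\cup\{\infty\}$. Denote by $\CT_K(\ab)$ the number of tables with marginals $(\ab)$ whose $(i,j)$ entry is at most $k_{ij}$. We assume that this number is positive. The capacity is
\[
\cpc_{\bm\alpha\bm\beta}(P_K):=\inf_{\bm x,\bm y>0}\ \bm x^{-\bm\alpha}\bm y^{-\bm\beta}P_K(\bm x,\bm y),
\qquad P_K:=\prod_{i,j}\,\sum_{\ell=0}^{k_{ij}}(x_iy_j)^\ell ,
\]
where a divergent series equals $+\infty$.

We write $H$ for Shannon entropy, with natural logarithms. Let $g_k(z)$ be the largest entropy of a distribution on $\{0,\dots,k\}$ with mean $z$, so that $g_\infty=g$. The maximizing distribution is geometric, truncated geometric or constant. The \emph{typical matrix} $(z_{ij})$ maximizes $\sum g_{k_{ij}}(z_{ij})$ over real matrices with marginals $(\ab)$ and $0\le z_{ij}\le k_{ij}$.

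Following~\cite{BH10}, let $X=(X_{ij})$ be the random table with independent entries, where $X_{ij}$ has the maximizing distribution on $\{0,\dots,k_{ij}\}$ with mean $z_{ij}$. Let $R_i$ and $C_j$ be its row and column sums, and let $\Sigma$ be the covariance matrix of $(R_2,\dots,R_m,C_1,\dots,C_n)$. For $K=\infty$ this is the matrix from the introduction.

\subsection{Main theorem}

\begin{theorem}[Main theorem]\label{t:main}
For all $\bm\alpha$, $\bm\beta$ and $K$ as above,
\[
2^{m+n-1}\,\frac{\cpc_{\bm\alpha\bm\beta}(P_K)}{\sqrt{\det(I+\Sigma)}}\ \ge\ \CT_K(\ab)\ \ge\ \frac1{6^{m+n-1}}\,\frac{\cpc_{\bm\alpha\bm\beta}(P_K)}{\sqrt{\det(I+\Sigma)}}\,.
\]
\end{theorem}

The closest earlier result is by Barvinok and Rudelson~\cite{BR}. They estimate the \emph{volume} of a polyhedron by a formula of the same shape, within a factor exponential in the number of equations. In their setting the relevant density is log-concave on Euclidean space. The corresponding property of lattice point counts is an open problem (\S\ref{ss:BM}), and our proof avoids it.

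\subsection{The entropy bound}
Let $\bar\alpha_i:=\min\{\alpha_i,\sum_jk_{ij}-\alpha_i\}$ and $\bar\beta_j:=\min\{\beta_j,\sum_ik_{ij}-\beta_j\}$. The main theorem of~\cite{BLP} can be written as
\begin{equation}\label{eq:BLP}
\CT_K(\ab)\ \ge\ \cpc_{\bm\alpha\bm\beta}(P_K)\,\exp\Bigl[-\sum_{i=2}^mg(\bar\alpha_i)-\sum_{j=1}^ng(\bar\beta_j)\Bigr].
\end{equation}
We replace the maximal entropies in this formula by the actual ones.

\begin{theorem}\label{t:entropy}
For all $\bm\alpha$, $\bm\beta$ and $K$ as above,
\[
\CT_K(\ab)\ \ge\ \cpc_{\bm\alpha\bm\beta}(P_K)\,\exp\Bigl[-\sum_{i=2}^mH(R_i)-\sum_{j=1}^nH(C_j)\Bigr].
\]
\end{theorem}

Both $R_i$ and $\sum_jk_{ij}-R_i$ are nonnegative, so $H(R_i)\le g(\bar\alpha_i)$. Similarly, $H(C_j)\le g(\bar\beta_j)$. Thus Theorem~\ref{t:entropy} implies~\eqref{eq:BLP} on every input. It is strictly stronger unless each of these sums is constant or, up to reflection, geometric. Moreover, \eqref{eq:massey} below gives
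\[
e^{H(R_i)}\le\sqrt{2\pi e\,(\Var R_i+1/12)}\,,
\]
so the loss per row is of the order of the standard deviation rather than the mean. For binary tables with nearly uniform typical matrix, Gurvits's bound~\cite{Gur15} remains better by a constant factor per row and column.

\subsection{Totally unimodular polytopes}\label{ss:TU}
A matrix is \emph{totally unimodular} (TU) if all its minors lie in $\{0,\pm1\}$. Let $A$ be an $r\times d$ TU matrix, and let $Q=\{x\in\R^d: 0\le x_j\le k_j\}$ with $k_j\in\N\cup\{\infty\}$. For $b\in\Z^r$, suppose that $\mathcal P=\{x\in Q:Ax=b\}$ is nonempty and bounded. Define
\[
\mathcal N(b):=\bigl|\mathcal P\cap\Z^d\bigr|,\qquad
\cpc_b:=\inf_{\theta\in\R^r}\ \sum_{x\in Q\cap\Z^d}e^{\langle\theta,Ax-b\rangle}.
\]
As in \S\ref{ss:def}, let the typical point $z$ maximize $\sum g_{k_j}(z_j)$ over $\mathcal P$. Let $X$ be the corresponding random vector, and let $\Sigma$ be the covariance matrix of $AX$.

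\begin{theorem}\label{t:TU}
We have
\[
2^r\,\frac{\cpc_b}{\sqrt{\det(I+\Sigma)}}\ \ge\ \mathcal N(b)\ \ge\ \frac1{40^{r}}\,\frac{\cpc_b}{\sqrt{\det(I+\Sigma)}}\,.
\]
For integer flows, i.e.\ when $A$ is the incidence matrix of a directed graph with one row deleted, $40$ can be replaced by $6$.
\end{theorem}

When all $k_j=\infty$, Leake and Mohammadi Yekta~\cite[Thm~1.1]{LMb} proved that $\cpc_b\ge\mathcal N(b)\ge e^{-r}(1+\|b\|_1)^{-r}\cpc_b$, and that the dependence on $\|b\|_1$ is tight. The ratio of the two bounds in Theorem~\ref{t:TU} does not depend on $b$, $k$ or $d$.

\subsection{Approximate log-concavity}\label{ss:BM}
Barvinok~\cite{Bar07} asked whether $\log\CT(\ab)$ satisfies Jensen's inequality for all convex combinations of marginals. He proved this up to a factor which grows with the marginals. The exact inequality for points on a line was proved in~\cite{LMb}. There the general case is posed for unimodular systems as Question~1.6, and proposed as a route to simply exponential bounds. We argue in the opposite direction.

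\begin{corollary}\label{c:BM}
In the setting of \S\ref{ss:TU}, let $\mu$ be a finitely supported probability measure on $\Z^r$ with mean $b\in\Z^r$. Then
\[
\mathcal N(b)\ \ge\ 80^{-r}\prod_s\mathcal N(s)^{\mu(s)}.
\]
For $K$-contingency tables, the factor $80^{-r}$ can be replaced by $12^{-(m+n-1)}$.
\end{corollary}

\section{Random tables and flows}\label{sec:random}

\subsection{The setup}
A sequence $\omega:\Z\to\R_{\ge0}$ is \emph{log-concave} if its support is an interval and $\omega(y)^2\ge\omega(y-1)\omega(y+1)$ for all $y$. An integer random variable is log-concave if its probability mass function is. Such variables have finite moments. Sums and differences of independent log-concave variables are log-concave.

Let $A$ be an $r\times d$ TU matrix with columns $a_1,\dots,a_d$. Let $X_1,\dots,X_d$ be arbitrary independent log-concave variables, with variances $v_j$. Put
\[
S:=AX,\qquad \Sigma:=\sum_jv_j\,a_ja_j^\T,\qquad F(A,v):=\sum_J\ \prod_{j\in J}v_j\,,
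\]
where $J$ runs over the linearly independent sets of columns, including $\varnothing$. By the Cauchy--Binet formula, $\det(I+\Sigma)$ is the same sum with each $J$ counted once for every nonzero $|J|\times|J|$ minor in the columns $J$. Hence
\begin{equation}\label{eq:F}
F(A,v)\ \le\ \det(I+\Sigma)\ \le\ 2^rF(A,v).
\end{equation}

\subsection{The results}

\begin{theorem}\label{t:prob}
\textup{(a)} For every $s\in\Z^r$,
\[
\PP(S=s)\ \le\ 2^{r/2}F(A,v)^{-1/2}\ \le\ 2^r\det(I+\Sigma)^{-1/2}.
\]
\textup{(b)} If $b:=\E S$ is an integer vector, then $\PP(S=b)\ge40^{-r}\det(I+\Sigma)^{-1/2}$.
\end{theorem}

Now let $A$ come from a directed graph on $V=\{0,1,\dots,r\}$. The arc $u\to u'$ gives the column $\bm e_u-\bm e_{u'}$, where $\bm e_0:=0$. For $U\subset V$, let $S(U)$ be the net flow of $X$ out of $U$. Let $T$ be any tree on $V$, not necessarily a subgraph. Deleting its $j$-th edge splits $V$ into two sets, and we denote one of them by $U_j$.

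\begin{theorem}\label{t:flow}
Suppose that $b:=\E S$ is an integer vector. Then for every tree $T$,
\begin{equation}\label{eq:tree}
\PP(S=b)\ \ge\ \exp\Bigl[-\sum_{j=1}^rH\bigl(S(U_j)\bigr)\Bigr].
\end{equation}
Moreover,
\begin{equation}\label{eq:flowdet}
\PP(S=b)\ \ge\ \det\bigl(4\pi e\,(\Sigma+\tfrac1{24}I)\bigr)^{-1/2}\ \ge\ 6^{-r}\det(I+\Sigma)^{-1/2}.
\end{equation}
\end{theorem}

\section{Log-concavity along lines}\label{sec:lines}

We use two standard facts about TU matrices~\cite{Sch}. The property is preserved by pivoting, by repeating or negating columns, and by appending unit vectors. Also, if $A$ is TU, $b$ is integral and $Q$ is a box with integer or infinite endpoints, then $\{x\in Q:Ax=b\}$ is the convex hull of its integer points.

The argument in this section is due to Leake and Mohammadi Yekta~\cite[\S3]{LMb}; for orientations of graphs it goes back to Csikv\'ari and Imolay~\cite{CI}. We include it because we need arbitrary log-concave weights.

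\begin{lemma}\label{l:center}
Let $Q=\prod_j[l_j,u_j]$ be a nonempty integer box with $A(l+u)=2b$, where $b\in\Z^r$. Let $\mathcal N_Q(s)$ be the number of integer points $x\in Q$ with $Ax=s$. Then $\mathcal N_Q(s)\le\mathcal N_Q(b)$ for all $s$.
\end{lemma}

\begin{proof}
Use induction on the number of integer points of $Q$. Counting pairs of solutions by their difference gives
\[
\mathcal N_Q(s)^2-\mathcal N_Q(s)\ =\sum_{w\in\Z^d\setminus\{0\},\ Aw=0}\mathcal N_{Q\cap(Q+w)}(s).
\]
Each nonempty box $Q\cap(Q+w)$ here is smaller than $Q$. Its lower and upper corners add up to $l+u+w$, and $A(l+u+w)=2b$. By induction, the right side is largest at $s=b$. The center of $Q$ solves $Ax=b$, so $\mathcal N_Q(b)\ge1$. Since $t^2-t$ is strictly increasing for $t\ge1$, the claim follows.
\end{proof}

\begin{lemma}\label{l:lines}
Let $\omega_1,\dots,\omega_d$ be summable log-concave sequences, and let
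\[
f(s):=\sum_{x\in\Z^d,\ Ax=s}\ \prod_j\omega_j(x_j).
\]
Then $y\mapsto f(s+yw)$ is log-concave for all $s,w\in\Z^r$.
\end{lemma}

\begin{proof}
The support of $f$ is the set of integer points in the image of a box under $A$, so it meets the line in an interval. For $b\in\Z^r$ we have
\[
f(b+w)f(b-w)\ =\sum_{At=2b}\ \ \sum_{Ax=b+w}\ \prod_j\omega_j(x_j)\,\omega_j(t_j-x_j).
\]
Fix $t$. The $j$-th factor is summable, log-concave in $x_j$, and symmetric about $t_j/2$. It is therefore a nonnegative combination of indicators of finite integer intervals centered at $t_j/2$. By Lemma~\ref{l:center}, the inner sum is largest at $w=0$. Hence $f(b+w)f(b-w)\le f(b)^2$.
\end{proof}

\section{Capacity with log-concave penalties}\label{sec:penalty}

The next lemma drives all our lower bounds. Its proof is Gurvits's induction~\cite{Gur08}, in the form used in~\cite{BLP,LMb}, with two changes. We insert a log-concave penalty for each variable, and we allow more variables than constraints. From now on, $f(s):=\PP(S=s)$.

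\begin{lemma}\label{l:key}
Let $W$ be an $r\times p$ matrix such that $[A\,|\,W]$ is TU. Let $\psi_1,\dots,\psi_p$ be log-concave sequences, each with sum at most $1$. Let $b\in\Z^r$, and let $Y$ be a random vector in $\Z^p$ with $\E Y=0$ and finite second moments. Then
\[
\log f(b)\ \ge\ \E\log f(b+WY)+H(Y)+\sum_{j=1}^p\E\log\psi_j(Y_j).
\]
\end{lemma}

The coordinates of $Y$ may be dependent.

\begin{proof}
We may multiply each $\psi_j(y)$ by $e^{-\varepsilon y^2}$ and let $\varepsilon\to0$ at the end. Then all the sums below converge. Let $w_j$ be the columns of $W$, and define
\[
G_\ell(t_1,\dots,t_\ell):=\sum_{y\in\Z^\ell}f\Bigl(b+\sum_{j\le\ell}y_jw_j\Bigr)\prod_{j\le\ell}\psi_j(y_j)\,e^{t_jy_j},\qquad G_0:=f(b).
\]
We claim that $\inf_{t_\ell}G_\ell\le G_{\ell-1}$ for all fixed $t_1,\dots,t_{\ell-1}$. Write
\[
G_\ell=\sum_{y_\ell\in\Z}q(y_\ell)\,\psi_\ell(y_\ell)\,e^{t_\ell y_\ell},\qquad\text{so that}\quad q(0)=G_{\ell-1}.
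\]
The sequence $q$ is log-concave, by Lemma~\ref{l:lines} for the matrix $[A\,|-w_1,\dots,-w_{\ell-1}]$.

If $q(0)>0$, we can choose $t_\ell$ so that $q(y)e^{t_\ell y}\le q(0)$ for all $y$. Then $G_\ell\le q(0)\sum_y\psi_\ell(y)\le q(0)$. If $q(0)=0$, then $q$ vanishes for all $y\ge0$ or for all $y\le0$, so $G_\ell\to0$ as $t_\ell\to+\infty$ or as $t_\ell\to-\infty$. This proves the claim, and hence $\inf_tG_p(t)\le f(b)$.

On the other hand, Jensen's inequality gives $\log\sum_y\Phi(y)\ge\E\log\Phi(Y)+H(Y)$ for every $\Phi\ge0$. Apply this to the sum $G_p(t)$. Since $\E\langle t,Y\rangle=0$, the resulting lower bound does not depend on $t$, and it is the right side in the lemma.
\end{proof}

We always choose $Y$ together with $X$, so that $WY=S-b$. Then $\E\log f(b+WY)=-H(S)$ and $H(Y)=H(S)+H(Y\mid S)$. The lemma becomes
\begin{equation}\label{eq:key}
\log f(b)\ \ge\ H(Y\mid S)+\sum_{j=1}^p\E\log\psi_j(Y_j).
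\end{equation}

One family of penalties is used twice. For $u>0$, let
\begin{equation}\label{eq:gauss}
\gamma_u(y):=(2\pi u)^{-1/2}\exp\Bigl[-\frac{y^2+1/12}{2u}\Bigr],\qquad y\in\Z.
\end{equation}
This is the geometric mean of the $N(0,u)$ density over $[y-\frac12,y+\frac12]$, so $\sum_y\gamma_u(y)\le1$. For an integer variable $\zeta$ with mean $0$, it follows that $H(\zeta)\le-\E\log\gamma_u(\zeta)$. Taking $u=\Var\zeta+1/12$ gives the well-known bound (see e.g.~\cite[Prop.~3.1]{BMM})
\begin{equation}\label{eq:massey}
H(\zeta)\ \le\ \tfrac12\log\bigl(2\pi e\,(\Var\zeta+1/12)\bigr).
\end{equation}

\section{Lower bounds}\label{sec:lower}

\subsection{Cuts and determinants}
Give each pair $p=\{u,u'\}\subset V$ a weight $v_p\ge0$, and put $a_p:=\pm(\bm e_u-\bm e_{u'})$. Let $\Sigma=\sum_pv_pa_pa_p^\T$ be the reduced Laplacian. By the Gomory--Hu theorem~\cite{GH}, there is a tree $T$ on $V$ such that each $U_j$ is a cut of minimum weight separating the two ends of the $j$-th edge of $T$. Let $\lambda_1\le\dots\le\lambda_r$ be the weights of these cuts.

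\begin{lemma}\label{l:GH}
For every $\varepsilon>0$, we have $\prod_{j=1}^r(\varepsilon+\lambda_j/2)\le\det(\varepsilon I+\Sigma)$.
\end{lemma}

A related bound on the number of spanning trees of a $k$-edge-connected graph was proved in~\cite{OT}.

\begin{proof}
We first recall an observation of Saran and Vazirani~\cite{SV}. If $V$ is partitioned into $\kappa+1$ parts, then the pairs joining different parts have total weight at least $\frac12(\lambda_1+\dots+\lambda_\kappa)$. Indeed, choose $\kappa$ edges of $T$ which form a spanning tree on the parts, and root this tree. Each part other than the root separates the ends of the edge to its parent. So its boundary has weight at least the value $\lambda_j$ of that edge. Summing over the parts counts each pair at most twice.

Let $M=\varepsilon I+\Sigma$, and give each pair the length $\rho_p:=a_p^\T M^{-1}a_p$. Take a minimum spanning tree of the complete graph on $V$ for these lengths, and let $\rho_1\ge\dots\ge\rho_r$ be its edge lengths. The vectors $a_p$ of its edges form a matrix with determinant $\pm1$. Hadamard's inequality, and comparison with the star centered at $0$, give
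\begin{equation}\label{eq:mst}
\prod_j\rho_j\ \ge\ \frac1{\det M}\qquad\text{and}\qquad\sum_j\rho_j\ \le\ \tr M^{-1}.
\end{equation}

For $t>0$, the pairs of length at most $t$ form a graph with $1+\#\{j:\rho_j>t\}$ components. Applying the observation to these components, we get
\[
\sum_{p\,:\,\rho_p>t}v_p\ \ge\ \frac12\sum_{j\,:\,\rho_j>t}\lambda_j .
\]
Integrating over $t$ gives $\tr(\Sigma M^{-1})=\sum_pv_p\rho_p\ge\frac12\sum_j\lambda_j\rho_j$. Therefore
\[
\sum_j(\varepsilon+\lambda_j/2)\,\rho_j\ \le\ \varepsilon\tr M^{-1}+\tr(\Sigma M^{-1})\ =\ r.
\]
By the AM--GM inequality, $\prod_j(\varepsilon+\lambda_j/2)\rho_j\le1$. Now use the first part of~\eqref{eq:mst}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:flow}}
Orient the $j$-th edge of $T$ out of $U_j$, and let $W$ be the incidence matrix of $T$ with the row of vertex $0$ deleted. Then $[A\,|\,W]$ comes from a directed graph, so it is TU. The unique solution of $WY=S-b$ is
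\[
Y_j=S(U_j)-\E S(U_j).
\]
This is an integer variable with mean $0$. It is log-concave, since $S(U_j)$ is a signed sum of the independent variables on the arcs crossing the cut. Take $\psi_j$ to be the law of $Y_j$. Then~\eqref{eq:key} is exactly~\eqref{eq:tree}.

Now weight each pair of vertices by the total variance of the arcs between them, and let $T$ be a Gomory--Hu tree. Then $\Var Y_j=\lambda_j$. By~\eqref{eq:tree} and~\eqref{eq:massey},
\[
f(b)\ \ge\ (4\pi e)^{-r/2}\prod_j\Bigl(\frac1{24}+\frac{\lambda_j}2\Bigr)^{-1/2}.
\]
Lemma~\ref{l:GH} and $4\pi e<36$ give~\eqref{eq:flowdet}. \qed

\subsection{Choosing $2r$ columns}
For a general TU matrix we have no Gomory--Hu tree. We use $2r$ auxiliary columns in place of $r$, and recover the cost of the extra columns from the term $H(Y\mid S)$ in~\eqref{eq:key}. They are selected by the method of volume sampling~\cite{AB,DWH}.

\begin{lemma}\label{l:sparse}
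There are columns $w_1,\dots,w_{2r}$ of $[A\,|\,I]$, with repetitions allowed, and numbers $u_j\ge1$, such that $\Gamma:=\sum_ju_jw_jw_j^\T$ is invertible and
\[
\tr(\Gamma^{-1}\Sigma)\le r,\qquad\det\Gamma\le12^r\det(I+\Sigma).
\]
\end{lemma}

\begin{proof}
Write $M:=I+\Sigma=\sum_wc_w\,ww^\T$, where $w$ runs over the nonzero columns of $[A\,|\,I]$ and $c_w\ge0$. Put $\rho(w):=w^\T M^{-1}w$. The numbers $c_w\rho(w)/r$ add up to $1$. Draw $w_1,\dots,w_{2r}$ independently from this distribution, and let
\[
\nu_j:=\rho(w_j)^{-1/2}M^{-1/2}w_j,\qquad D:=\sum_j\nu_j\nu_j^\T .
\]
The $\nu_j$ are unit vectors with $\E\,\nu_j\nu_j^\T=I/r$. By the Cauchy--Binet formula, every principal $\ell\times\ell$ minor of $D$ has expectation $\binom{2r}{\ell}\ell!\,r^{-\ell}$. Hence
\[
\frac{\E\tr\operatorname{adj}D}{\E\det D}\ =\ \frac{r^2}{r+1}\ <\ r .
\]
So for some outcome $0\le\tr\operatorname{adj}D<r\det D$. Fix this outcome. Then $D$ is invertible and $\tr D^{-1}<r$.

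Put $u'_j:=1/\rho(w_j)$ and $u_j:=1+u_j'$. Let $\Gamma':=\sum_ju_j'w_jw_j^\T=M^{1/2}DM^{1/2}$. Since $\Gamma\succeq\Gamma'$ and $\Sigma\preceq M$, we have $\tr(\Gamma^{-1}\Sigma)\le\tr D^{-1}\le r$.

Let $W$ be the matrix with columns $w_j$. Then $\det\Gamma=\sum_J\prod_{j\in J}(1+u_j')$, where $J$ runs over the at most $4^r$ bases of $W$. Each term is at most $F(W,u')$. By~\eqref{eq:F},
\[
\det\Gamma\ \le\ 4^r\det(I+\Gamma')\ \le\ 4^r\det(M+\Gamma')\ =\ 4^r\det M\,\det(I+D).
\]
Finally, $\tr(I+D)=3r$ implies $\det(I+D)\le3^r$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:prob}(b)}
Take $W$, $u_j$ and $\Gamma$ from Lemma~\ref{l:sparse}. Then $[A\,|\,W]$ is TU, and $\Gamma=WUW^\T$ for $U:=\diag(u_j)$. Denote by $\phi_U$ and $\phi_\Gamma$ the centered Gaussian densities with these covariance matrices. We first solve $W\xi=S-b$ over the reals, and then round.

Let $G\sim N(0,U)$ be independent of $X$, and put
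\[
\xi:=G+UW^\T\Gamma^{-1}(S-b-WG).
\]
Then $W\xi=S-b$ and $\E\xi=0$. Given $S=s$, the vector $\xi$ has the law of $G$ conditioned on $WG=s-b$.

Fix a basis among the columns of $W$, and let $\xi'\in\R^r$ consist of the coordinates of $\xi$ outside this basis. The linear map $\xi\mapsto(W\xi,\xi')$ has determinant $\pm1$. So the conditional density of $\xi'$ given $S$ is $\phi_U(\xi)/\phi_\Gamma(S-b)$, and its conditional differential entropy is
\begin{equation}\label{eq:h}
h(\xi'\mid S)\ =\ \E\log\phi_\Gamma(S-b)-\E\log\phi_U(\xi).
\end{equation}

The polytope $\{y:Wy=S-b,\ \lfloor\xi_j\rfloor\le y_j\le\lceil\xi_j\rceil\ \text{for all }j\}$ contains $\xi$ and has integer vertices. Let $Y$ be a random vertex whose conditional mean given $\xi$ is $\xi$. Then
\[
WY=S-b,\qquad\E Y=0,\qquad\E Y_j^2\le\E\xi_j^2+\tfrac14 .
\]
Given $Y$, the vector $\xi'$ lies in a cube of side $2$. Therefore
\begin{equation}\label{eq:round}
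h(\xi'\mid S)\ \le\ H(Y\mid S)+h(\xi'\mid Y,S)\ \le\ H(Y\mid S)+r\log2 .
\end{equation}

Use the penalties $\psi_j=\gamma_{u_j}$ from~\eqref{eq:gauss}. Since $u_j\ge1$,
\begin{equation}\label{eq:pen}
\sum_j\E\log\psi_j(Y_j)\ \ge\ \E\log\phi_U(\xi)-\sum_{j=1}^{2r}\frac{\frac14+\frac1{12}}{2u_j}\ \ge\ \E\log\phi_U(\xi)-\frac r3\,.
\end{equation}
Substitute \eqref{eq:h}, \eqref{eq:round} and~\eqref{eq:pen} into~\eqref{eq:key}. The terms with $\phi_U$ cancel, and we obtain
\[
\log f(b)\ \ge\ -\frac12\log\det(2\pi\Gamma)-\frac12\tr(\Gamma^{-1}\Sigma)-r\log2-\frac r3\,.
\]
By Lemma~\ref{l:sparse}, this gives $f(b)\ge(96\pi e^{5/3})^{-r/2}\det(I+\Sigma)^{-1/2}$. It remains to note that $96\pi e^{5/3}<1600$. \qed

\section{Upper bound}\label{sec:upper}

\subsection{One variable}
We use the following result of Bobkov, Marsiglietti and Melbourne~\cite[Thm~1.1]{BMM}. If $\zeta$ is log-concave, then
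\begin{equation}\label{eq:BMM}
\max_y\PP(\zeta=y)\ \le\ 2\,(1+4\Var\zeta)^{-1/2}\ \le\ (\Var\zeta)^{-1/2}.
\end{equation}
If $\zeta$ is also symmetric, then the maximum is at most $(1+2\Var\zeta)^{-1/2}$.

\begin{lemma}\label{l:Lp}
Let $\zeta$ be log-concave with variance $v>0$, and let $\chi(t):=\E e^{2\pi it\zeta}$. Then for all real $p\ge2$,
\[
\int_0^1|\chi(t)|^p\,dt\ \le\ \Bigl(\frac{16}9\,pv\Bigr)^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $p=2k$ with $k$ an integer, the integral is the probability that a symmetric log-concave variable with variance $2kv$ equals $0$. So it is at most $(4kv)^{-1/2}$. For $p=2(k+\tau)$ with $0\le\tau\le1$, H\"older's inequality gives the bound $\bigl(4v\,k^{1-\tau}(k+1)^\tau\bigr)^{-1/2}$. Comparing the geometric and harmonic means, we have
\[
k^{1-\tau}(k+1)^\tau\ \ge\ \frac{k(k+1)}{k+1-\tau}\ \ge\ \frac{k(k+1)}{(k+\frac12)^2}\,(k+\tau)\ \ge\ \frac89\cdot\frac p2\,.\qedhere
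\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:prob}(a)}
We follow the two-case scheme of Ball's bound for sections of the cube~\cite{Ball}; see also~\cite{BR}. By~\eqref{eq:F}, it suffices to show that $f(s)^2F(A,v)\le2^r$ for all $s$. We use induction on $r$, the case $r=0$ being trivial. Define a probability measure on independent sets of columns, and its marginals, by
\[
\mu(J):=\frac{\prod_{j\in J}v_j}{F(A,v)}\,,\qquad q_j:=\sum_{J\ni j}\mu(J).
\]
Note that $\sum_jq_j\le r$.

\smallskip\noindent
\emph{Case 1: $q_j>\frac12$ for some $j$.} After pivoting, we may assume that $a_j$ is the first unit vector. Let $A'$ be $A$ with the first row and the $j$-th column deleted, and let $v'$ be $v$ with $v_j$ deleted. Then $v_jF(A',v')=q_jF(A,v)$, so $F(A,v)\le2v_jF(A',v')$. The variable $X_j$ appears only in $S_1$. Conditioning on the other variables and using~\eqref{eq:BMM}, we get
\[
f(s)\ \le\ v_j^{-1/2}\ \PP(S_2=s_2,\dots,S_r=s_r).
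\]
The claim follows from the induction hypothesis for $A'$.

\smallskip\noindent
\emph{Case 2: $q_j\le\frac12$ for all $j$.} Below, products and sums are over the $j$ with $q_j>0$ and the $J$ with $\mu(J)>0$. Let $\chi_j(t)=\E e^{2\pi itX_j}$. By Fourier inversion on the torus $(\R/\Z)^r$,
\[
f(s)\ \le\ \int\prod_j\bigl|\chi_j(\langle\theta,a_j\rangle)\bigr|\,d\theta
\ =\ \int\prod_J\Bigl[\,\prod_{j\in J}\bigl|\chi_j(\langle\theta,a_j\rangle)\bigr|^{1/q_j}\Bigr]^{\mu(J)}d\theta .
\]
For an independent set $J$, the map $\theta\mapsto(\langle\theta,a_j\rangle)_{j\in J}$ is a surjective homomorphism of tori, so it takes Haar measure to Haar measure. H\"older's inequality and Lemma~\ref{l:Lp} now give
\[
f(s)^2\ \le\ \prod_j\Bigl(\int_0^1|\chi_j|^{1/q_j}\Bigr)^{2q_j}\ \le\ \prod_j\Bigl(\frac{9q_j}{16v_j}\Bigr)^{q_j}.
\]
On the other hand, subadditivity of entropy and $-(1-q)\log(1-q)\le q$ imply
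\[
\log F(A,v)\ =\ H(\mu)+\sum_jq_j\log v_j\ \le\ \sum_jq_j\log\frac{e\,v_j}{q_j}\,.
\]
Therefore $f(s)^2F(A,v)\le(9e/16)^{\sum_jq_j}\le2^r$. \qed

\section{Proofs of the results}\label{sec:proofs}

\subsection{From probabilities to counts}
We use the notation of \S\ref{ss:TU}. The next lemma is the maximum entropy identity of~\cite{BH10}, including the case when $b$ lies on the boundary.

\begin{lemma}\label{l:maxent}
Let $\Phi$ be the smallest face of the polyhedron $AQ$ which contains $b$. Then $\cpc_b=e^{H(X)}$, and there is $\theta\in\R^r$ such that
\[
\mathcal N(s)\ =\ \cpc_b\,e^{-\langle\theta,s-b\rangle}\,\PP(AX=s)\qquad\text{for all }s\in\Phi\cap\Z^r.
\]
\end{lemma}

\begin{proof}
Choose $\eta$ so that $\Phi$ is the set where $\langle\eta,\cdot\rangle$ is maximal on $AQ$. Then $Q':=\{x\in Q:Ax\in\Phi\}$ is the face of $Q$ obtained by fixing each coordinate with $\langle\eta,a_j\rangle\ne0$ at an endpoint. Since $b$ is in the relative interior of $\Phi=AQ'$, the polytope $\mathcal P$ meets the relative interior of $Q'$. For $k\ge1$, the function $g_k$ is strictly concave and has infinite slope at the finite endpoints of its domain. Hence $z$ is in the relative interior of $Q'$.

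For each coordinate which is not fixed on $Q'$, we have $\PP(X_j=\ell)\propto\exp(-g'_{k_j}(z_j)\,\ell)$. By Lagrange's condition, there is $\theta$ with $-g_{k_j}'(z_j)=\langle\theta,a_j\rangle$ for all such $j$. Thus
\[
\PP(X=x)=Z^{-1}e^{\langle\theta,Ax-b\rangle}\qquad\text{for all }x\in Q'\cap\Z^d,
\]
where $Z$ is the normalizing constant. Since $\E AX=b$, we have $Z=e^{H(X)}$.

It remains to show that $Z=\cpc_b$. At any point $\theta'$, the sum which defines $\cpc_b$ is at least $Z\,\E e^{\langle\theta'-\theta,AX-b\rangle}\ge Z$. At $\theta'=\theta+t\eta$, this sum is finite for large $t$ and decreases to $Z$ as $t\to\infty$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:main}, \ref{t:entropy} and~\ref{t:TU}}
The variables $X_j$ are independent and log-concave, and $\E AX=b$. By Lemma~\ref{l:maxent}, we have $\mathcal N(b)=\cpc_b\cdot\,\PP(AX=b)$. So Theorem~\ref{t:TU} follows from Theorems~\ref{t:prob} and~\ref{t:flow}.

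A contingency table is a flow on the complete bipartite graph, with arcs directed from rows to columns. Take the first row as the vertex $0$, so that $r=m+n-1$ and $S=(R_2,\dots,R_m,-C_1,\dots,-C_n)$. The signs do not affect $\det(I+\Sigma)$. The expression which defines $\cpc_{\bm\alpha\bm\beta}(P_K)$ is invariant under $(\bm x,\bm y)\mapsto(t\bm x,\bm y/t)$. So we may set $x_1=1$, and this capacity equals $\cpc_b$. This proves Theorem~\ref{t:main}. Theorem~\ref{t:entropy} is~\eqref{eq:tree} for the star centered at the first row. \qed

\subsection{Proof of Corollary~\ref{c:BM}}
We may assume that $\mathcal N(s)>0$ on the support of $\mu$. Then this support lies in $AQ$. Since its mean is $b$, it lies in the face $\Phi$. By Lemma~\ref{l:maxent} and Theorem~\ref{t:prob}(a),
\[
\prod_s\mathcal N(s)^{\mu(s)}\ =\ \cpc_b\,\prod_s\PP(AX=s)^{\mu(s)}\ \le\ \frac{2^r\cpc_b}{\sqrt{\det(I+\Sigma)}}\,.
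\]
Now apply the lower bound in Theorem~\ref{t:TU} or Theorem~\ref{t:main}. \qed

\section{Examples}\label{sec:examples}

\subsection{Sharpness}\label{ss:sharp}
Let $m=1$. Then $\CT_K(\ab)=1$, and Theorem~\ref{t:entropy} is an equality. Consider the ratio
\[
\CT_K(\ab)\,\sqrt{\det(I+\Sigma)}\,\big/\cpc_{\bm\alpha\bm\beta}(P_K).
\]
For $K=\infty$ and $\bm\beta=(t,\dots,t)$, it equals $\bigl(e^{-g(t)}\sqrt{1+t+t^2}\bigr)^n$. This is $1$ at $t=0$, and tends to $e^{-n}$ as $t\to\infty$. So the exponential gap in Theorem~\ref{t:intro} cannot be removed, and the constant $2$ cannot be lowered below $1$.

If instead all $k_{1j}=2t$, then the entries of $X$ are uniform, and the ratio tends to $12^{-n/2}$. So the constant $6$ in Theorem~\ref{t:main} cannot be lowered below $\sqrt{12}\approx3.46$.

\subsection{Uniform marginals}\label{ss:uniform}
Let $m=n$ and $K=\infty$, and let all marginals equal $s$. Then $z_{ij}=z:=s/n$, $v_{ij}=v:=z(z+1)$ and $\cpc_{\bm\alpha\bm\beta}=e^{n^2g(z)}$. The complete bipartite graph has $n^{2n-2}$ spanning trees, so $F\ge n^{2n-2}v^{2n-1}$. For $s\ge1$, Theorems~\ref{t:entropy} and~\ref{t:prob}(a) give
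\begin{equation}\label{eq:unif}
n^{1-n}\Bigl(\frac2v\Bigr)^{n-\frac12}\ \ge\ \frac{\CT(\ab)}{\cpc_{\bm\alpha\bm\beta}}\ \ge\ \Bigl(2\pi e\bigl(nv+\tfrac1{12}\bigr)\Bigr)^{-n+\frac12}.
\end{equation}
For $s=n$, both sides are $n^{-n}e^{O(n)}$. By contrast, the factor in~\eqref{eq:BLP} is $n^{-2n}e^{O(n)}$, and the factor $(1+z)^{1-2n}$ in Shapiro's upper bound~\cite{Sha} is $e^{-O(n)}$.

The table shows decimal logarithms, rounded to the nearest integer. The bounds are computed from the formulas above. The actual values are quoted from~\cite[\S10.1]{BLP}, and the last one is an asymptotic estimate.

\begin{center}\small
\begin{tabular}{cc|cc|c|cc}
$n$&$s$&Shapiro UB&UB \eqref{eq:unif}&Actual&LB \eqref{eq:unif}&LB \eqref{eq:BLP}\\ \hline
10&20&74&69&59&54&50\\
18&13&157&147&128&120&110\\
100&1000&14346&14182&14073&14028&13870
\end{tabular}
\end{center}

\section{Final remarks}\label{sec:final}

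\subsection{}
We neither prove nor disprove the exact inequality in Barvinok's question: Corollary~\ref{c:BM} loses an exponential factor. Applied to the law of $S$, the exact inequality would give
\[
\mathcal N(b)\ \ge\ \cpc_b\,e^{-H(S)},
\]
which replaces the sum of entropies in Theorem~\ref{t:entropy} by the joint entropy. This bound does hold when the typical point $z$ is integral. Indeed, apply Lemma~\ref{l:key} with $W=A$, with $Y=X-z$, and with $\psi_j$ the law of $Y_j$. In general, since $e^{-H(S)}\le\max_sf(s)$, our results give it up to a factor of $12^{r}$ for flows and $80^r$ for all TU matrices.

\subsection{}
We do not know the optimal constants in Theorem~\ref{t:main}. By \S\ref{ss:sharp}, they lie in $[1,2]$ and $[\sqrt{12},6]$. We made no attempt to optimize the constant $40$.

\subsection{}
The typical point solves a concave maximization problem, and it determines both $\cpc_b$ and $\Sigma$. So our estimates can be evaluated deterministically by convex programming; cf.\ \cite[\S11.2]{BLP} and~\cite[Thm~1.3]{LMb}. We have not carried out the bit complexity analysis here. Randomized approximation schemes for cell-bounded tables were recently announced in~\cite{CL,OAI}. They are far more accurate, but they are algorithms rather than formulas. According to~\cite{LMb}, no such scheme is known for general TU polytopes.

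\end{document}
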